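\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[a4paper, margin = 2.54cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\begin{document}

\title{The Thermodynamic Limit for Matter with Spin\\Coupled to the Quantized Radiation Field}
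\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the free energy per unit volume of neutral matter has a thermodynamic limit when electrons and nuclei interact through Coulomb forces and through the quantized, ultraviolet cut-off electromagnetic field. The kinetic energy of an electron is a fractional Pauli operator of order $2s$, with $1/2\le s\le 1$. For $s>1/2$, and in particular for the standard model of non-relativistic quantum electrodynamics, there is no restriction on the fine structure constant $\alpha$, the nuclear charge $Z$, the cutoff, the density or the temperature. In the relativistic case $s=1/2$ we require that $Z\alpha<2/\pi$ and that $\alpha$ be small. The limit is a convex function of the density and does not depend on the shape of the container. This solves a problem formulated by Lieb and Loss, who proved the lower bound. We obtain the same conclusion for matter in a self-generated classical magnetic field without cutoff, at small coupling.
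\end{abstract}

\section{Introduction}

\subsection{Brief Review of Lieb-Thirring Inequalities and Stability with Spin}
Lieb and Thirring \cite{LT} introduced their bound on eigenvalue sums in order to show that the energy of matter is bounded below by a constant times the number of particles. The bound is insensitive to magnetic fields as long as spin is ignored. The Pauli operator $(\sigma\cdot(p-A))^2$, on the other hand, can have zero modes, and the energy of the field $B=\curl A$ has to enter. Lieb, Loss and Solovej \cite{LLS} proved that
\begin{gather}
\Tr\big[(\sigma\cdot(p-A))^2+W\big]_-\le C\int W_-^{5/2}+C\Big(\int |B|^2\Big)^{3/4}\Big(\int W_-^4\Big)^{1/4},\label{eq.LLS}
\end{gather}
and that matter in a self-generated classical field is stable if $\alpha$ and $Z\alpha^2$ are small. Bley and Fournais \cite{BF}, whose article is the starting point of the present one, obtained bounds of this kind for the powers $|\sigma\cdot(p-A)|^{2s}$, $1/2\le s\le1$, with the critical Hardy term subtracted. They deduced the stability of the relativistic one-electron atom with spin at the critical charge, and in \cite{BF2} they extended the magnetic Scott correction of \cite{EFS} to that charge.

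Inequalities in terms of the field energy also apply when the field is quantized. Stability of non-relativistic matter coupled to the cut-off radiation field was proven for small coupling by Bugliaro, Fr\"ohlich and Graf \cite{BFG}, and for all couplings by Fefferman, Fr\"ohlich and Graf \cite{FFG}. The book \cite{LS} surveys the subject.

\subsection{The Thermodynamic Limit and the Inclusion of the Field}
Stability is one half of the statement that matter is extensive. The other half is that the free energy per unit volume converges, to a limit that does not depend on the container. For purely electrostatic forces this is the theorem of Lieb and Lebowitz \cite{LLe}. Other methods are due to Fefferman \cite{Fe}, for crystals, and to Hainzl, Lewin and Solovej \cite{HLS}, who also allow a prescribed magnetic field acting on the orbital motion. Griffiths \cite{Gr} treated magnetic dipoles with a given pair interaction.

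For matter that generates its own electromagnetic field the problem was formulated by Lieb and Loss \cite{LLo}. They defined the free energy, taking into account that photons are not confined to the container, and proved a lower bound proportional to the number of particles. To our knowledge the existence of the limit has remained open.

The difficulty is that two samples cannot simply be placed side by side. They share one field, so there is no product state. Moreover, a sample may be magnetized. Its stray field is then of order one in its neighbor, and its vector potential is of the order of the diameter. The kinetic energy is not linear in $A$, so this effect is removed neither by averaging over rotations, as in \cite{LLe}, nor by time reversal, as in \cite{Gr}.

\subsection{Main Results}
We use units with $\hbar=c=1$ and put $q=\sqrt{4\pi\alpha}$, $p_A=-i\nabla+qA$ and $\cP_A=\sigma\cdot p_A$, so that $\cP_A^2=p_A^2+q\,\sigma\cdot B$. A subscript $U$ indicates Dirichlet conditions on a bounded open set $U\subset\R^3$. The electrons are fermions of spin $1/2$ and mass $m>0$, with kinetic energy $t(\cP_{A,U}^2)$, where
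\begin{gather}
t(\lambda)=\frac{(\lambda+m^2)^s-m^{2s}}{2s\,m^{2s-1}},\qquad \tfrac12\le s\le1 .
\end{gather}
Thus $t(\lambda)=\lambda/2m$ for $s=1$, and $t(\lambda)=\sqrt{\lambda+m^2}-m$ for $s=1/2$. The nuclei are spinless bosons or fermions of mass $m'>0$ and charge $Z\in\{1,2,\dots\}$. On the Fock space $\cF(U)$ of electrons and nuclei in $U$ we define
\begin{gather}
\cK_U(A)=\sum_{\rm electrons}t(\cP_{A,U}^2)+\sum_{\rm nuclei}\frac{(-i\nabla-ZqA)_U^2}{2m'},\qquad
V=\alpha\sum_{i<l}\frac{z_iz_l}{|x_i-x_l|},
\end{gather}
and $h_U(A)=\cK_U(A)+V$. The sum in $V$ runs over all pairs of particles, and $z_i\in\{-1,Z\}$.

As in \cite{LLo}, the photons live in a large box, the universe. We take the torus $\TT=\R^3/R\Z^3$, with $R$ an integer. With the usual polarization vectors $e_\lambda(k)$ and annihilation operators $c_\lambda(k)$, where $0\ne k\in(2\pi/R)\Z^3$ and $\lambda=1,2$,
\begin{gather}
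\mathbf A(x)=\sum_{k,\lambda}\frac{\chi(k)\,e_\lambda(k)}{\sqrt{2|k|R^3}}\big(c_\lambda(k)e^{ik\cdot x}+c_\lambda^*(k)e^{-ik\cdot x}\big),\qquad H_f=\sum_{k,\lambda}|k|\,c^*_\lambda(k)c_\lambda(k).
\end{gather}
The cutoff $\chi\in C_0^\infty(\R^3)$ is radial and $0\le\chi\le1$. We choose the unit of length so that $\chi$ is supported in $|k|\le1$. The Hamiltonian is the form sum $H=h_\Omega(\mathbf A)+H_f$, restricted to $N$ nuclei and $ZN$ electrons. At temperature $T>0$ the free energy, with that of the empty universe subtracted, is
\begin{gather}
F(\Omega,N,R)=-T\log\frac{\Tr e^{-H/T}}{\Tr e^{-H_f/T}}.\label{eq.F}
\end{gather}
At $T=0$ we let $F$ be the ground state energy of $H$.

We call $(\Omega_j,N_j,R_j)$ an \emph{admissible sequence of density $\rho>0$} if the $\Omega_j$ are open subsets of $[-R_j/4,R_j/4]^3$, if $N_j/|\Omega_j|\to\rho$, and if van Hove's condition holds:
\begin{gather}
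\frac{|\{x:\dist(x,\partial\Omega_j)<r\}|}{|\Omega_j|}\to0\qquad\text{for every }r>0 .
\end{gather}

\begin{theorem}[Thermodynamic Limit with the Quantized Field]\label{thm.main}
For each $0<\nu<2/\pi$ there is a number $\alpha_0(\nu)>0$ such that the following holds. Suppose that
\begin{gather}
\tfrac12<s\le1,\qquad\text{or}\qquad s=\tfrac12,\quad Z\alpha\le\nu,\quad\alpha\le\alpha_0(\nu).\label{eq.hyp}
\end{gather}
Then for every $T\ge0$ there is a convex function $f:(0,\infty)\to\R$ such that
\begin{gather}
\lim_{j\to\infty}\frac{F(\Omega_j,N_j,R_j)}{|\Omega_j|}=f(\rho)
\end{gather}
for every admissible sequence of density $\rho$.
\end{theorem}

The universe may grow arbitrarily fast. A diagonal argument therefore gives the result for the order of limits proposed by Lieb and Loss.

\begin{corollary}[Infinite Universe]
Under the same assumptions, $\liminf_{R\to\infty}F(\Omega_j,N_j,R)$ and $\limsup_{R\to\infty}F(\Omega_j,N_j,R)$ are both equal to $(f(\rho)+o(1))|\Omega_j|$ as $j\to\infty$.
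\end{corollary}

The proof also covers the self-generated classical field considered in \cite{LLS,EFS,BF}, which has no cutoff. Its free energy is
\begin{gather}
F^{\rm cl}(\Omega,N)=\inf_{A\in C_0^\infty}\Big\{-T\log\Tr e^{-h_\Omega(A)/T}+\frac12\int_{\R^3}|B|^2\Big\},\label{eq.Fcl}
\end{gather}
with the same particle numbers and the same convention at $T=0$.

\begin{theorem}[Thermodynamic Limit with a Classical Field]\label{thm.classical}
Assume \eqref{eq.hyp}, and if $s>1/2$ assume also that $Z\alpha^2$ is smaller than a certain universal constant. Then the conclusion of Theorem \ref{thm.main} holds for $F^{\rm cl}$.
\end{theorem}

We do not compute $\alpha_0(\nu)$, and we do not reach the endpoint $Z\alpha=2/\pi$. The cutoff $\chi$ is fixed throughout.

\subsection{The Strategy of Proof and the Main Tools}
Given two admissible sequences of the same density, we cut the equilibrium states of the first into cubes and build trial states for the second out of the pieces. This shows that the upper limit along any sequence is at most the lower limit along any other. There are three main steps.

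First, the field is split at a small momentum $\delta$. The soft photons can be replaced by a classical magnetic field, at a cost $O(\delta)$ per unit volume of the \emph{container}. The hard photons are exactly equivalent to a lattice of oscillators with a spectral gap and rapidly decaying couplings, and such a lattice can be cut.

Second, we cut out a cube of side $L$ at a random position. The resulting random cell has vanishing mean charge density. The electrostatic energy summed over all large length scales is extensive, so little of it sits at the scale $L$. This makes the cut inexpensive.

Third, we close the magnetic flux. The normal component of a magnetic field is unchanged by a reflection. Hence the mirror images of \emph{one} cell fit together into a divergence-free field, whose vector potential is periodic and can be cut off cheaply around a block of many images. Such a block has no macroscopic stray field, whatever the magnetization of the cell. The new container is filled with independent blocks.

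Several tools are borrowed. The Golden-Thompson inequality was applied to this problem in \cite{LLo}. Localization of fractional Pauli operators by a pull-out formula is taken from \cite{EFS,BF}, and the use of the BKS inequality from \cite{LSS}. Averaging over the position of a tiling goes back to \cite{CLY,GS}. Constructions by reflection are familiar from classical electrostatic variational problems \cite{ACO,SS}.

\subsection{The Structure of the Article}
Section \ref{sec.matter} contains the estimates on matter in a given field. They are of a known type, but we need them in a local form and with a remainder, so we prove them. Section \ref{sec.field} treats the radiation field. The random cell is constructed in Section \ref{sec.cut}. In Section \ref{sec.paste} we assemble the cells and prove the main theorems. An appendix contains two elementary facts.

\section{Main Estimates}\label{sec.matter}
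We assume \eqref{eq.hyp}, and until the end of Section \ref{sec.paste} we take $T>0$. Constants $C$ may depend on the parameters of the model, on $T$ and on $\rho$. Any other dependence is shown by a subscript. We write $\av{X}$ for the expectation of $X$ in the state under discussion, $S$ for the von Neumann entropy, and $\cN$ for the total number of electrons and nuclei. We put $U^+=\{x:\dist(x,U)<4\}$ and
\begin{gather}
\Pi_U=\sum_{\rm electrons}|p_{A,U}|,\qquad \cW=\int_{\R^3}\frac{|\sum_iz_ie^{ik\cdot x_i}|^2}{|k|^2(1+|k|^2)}\,dk,\qquad \cB_U=10^{-3}\|B\|^2_{H^3(U^+)}.
\end{gather}
Here $|p_{A,U}|=(p_{A,U}^2)^{1/2}$, and $\|B\|^2_{H^3(E)}=\sum_{|\gamma|\le3}\int_E|\partial^\gamma B|^2$ is a sum of $20$ terms.

In this section $A$ is a smooth classical vector potential. The operators $\mathbf A(x)$ commute with each other, so the estimates apply to the quantized field in the representation in which it acts by multiplication.

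\begin{lemma}[Comparison of Kinetic Energies]\label{lem.kin}
\leavevmode
\begin{enumerate}
\item[(a)] If the $U_i\subset\Omega$ are disjoint, then $\cK_\Omega\le\sum_i\cK_{U_i}$ on $\bigotimes_i\cF(U_i)\subset\cF(\Omega)$.
\item[(b)] Let $\sum\theta_i^2=1$ and $\sum|\nabla\theta_i|^2\le\varepsilon$ on $\Omega$, with $\theta_iH_0^1(\Omega)\subset H^1_0(U_i)$. Let $\mathcal J:\cF(\Omega)\to\bigotimes_i\cF(U_i)$ be the isometry induced by $\psi\mapsto(\theta_i\psi)_i$. Then
\begin{gather*}
\mathcal J^*\sum\cK_{U_i}\mathcal J\le\cK_\Omega+C\varepsilon\cN,\qquad\mathcal J^*\sum\Pi_{U_i}\mathcal J\le\Pi_\Omega+\sqrt\varepsilon\,\cN .
\end{gather*}
\item[(c)] For $L\ge1$, $\cK_U(A')\le(1+L^{-1})\cK_U(A)+CL\,\cN\sup_U|A-A'|^2$.
\item[(d)] If $A'$ is a random field with mean zero, then $\E\,\cK_U(A+A')\le\cK_U(A)+C\cN\sup_U\E|A'|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X,Y\ge0$, and let $I$ be an isometry with $I^*XI\le Y$ in the sense of forms. Then
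\begin{gather}
I^*t(X)I\le t(Y),\qquad I^*\sqrt X\,I\le\sqrt Y.\label{eq.pull}
\end{gather}
This is the pull-out formula. It holds because $\sqrt\lambda$, and $t(\lambda)$ for $s<1$, are positive superpositions of the functions $u\lambda/(u+\lambda)$, $u>0$, and
\begin{gather*}
\big(\psi,uX(u+X)^{-1}\psi\big)=\inf_\varphi\big\{\|X^{1/2}\varphi\|^2+u\|\psi-\varphi\|^2\big\}.
\end{gather*}
For the second order operators, (a) is trivial, (b) is the IMS formula, and (c) and (d) follow by expanding the square. Now apply \eqref{eq.pull} together with $t((1+x)\lambda+y)\le(1+x)t(\lambda)+y/2m$ for $x,y\ge0$. In (d), $I$ maps $\psi$ to the constant random vector $\psi$.
\end{proof}

The next estimate is the reason why no smallness assumption is needed for $s>1/2$. Finer bounds in the same spirit can be found in \cite{BFFGS,ES}.

\begin{theorem}[Pauli-Lieb-Thirring Inequality for Smooth Fields]\label{thm.plt}
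For $G\ge1$, with a universal constant $C$,
\begin{gather}
\Tr\big(G^2\cP_{A,U}^2-q|B|\big)_-^{1/2}\le \frac{Cq^2}{G}\|B\|^2_{H^3(U^+)}+CG^{11}|U^+|.
\end{gather}
\end{theorem}
\begin{proof}
We may take $q=1$. By the IMS formula we localize to those cubes $n+(-1,1)^3$, $n\in\Z^3$, that meet $U$. On such a cube let $b_n=G^6+\sup(|B|+|\nabla B|)$, and localize further to $O(r^{-3})$ boxes with sides at most $2r$, where $r=Gb_n^{-1/2}\le1$. The localization errors for $\cP_A^2$ are at most $Cb_n/G^2$.

On each box there is, by Lemma \ref{lem.gauge}, a gauge in which $|A-A_0|\le Cb_nr^2=CG^2$, where $A_0$ generates a constant field of strength $B_0\le b_n$. Since $G^4\le b_n/G^2$, the localized operator is bounded below by $\frac12G^2(\cP_{A_0}^2-E)$ with $E=Cb_n/G^2$. On the diagonal, the spin trace of the kernel of $e^{-\cP_{A_0}^2/E}$ in $\R^3$ is
\begin{gather*}
\Big(\frac E{4\pi}\Big)^{1/2}\frac{B_0}{2\pi}\coth\frac{B_0}E\le CE^{1/2}(E+b_n).
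\end{gather*}
Hence a box carries at most $Cr^3b_n^{3/2}/G$ negative eigenvalues, each of modulus at most $Cb_n$. By the min-max principle the trace in question is at most $CG^{-1}\sum_nb_n^2$. The embedding $H^3\subset C^1$ completes the proof.
\end{proof}

We shall use the following known results. The first two are the BKS inequality \cite{BKS,LSS}, for $X,Y\ge0$, and a magnetic Lieb-Thirring inequality \cite{LS}:
\begin{gather}
\Tr(X-Y)_-\le\Tr(X^2-Y^2)_-^{1/2},\qquad \Tr(p_{A,U}^2-W)_-^{1/2}\le C\int_UW^2 .\label{eq.bks}
\end{gather}
Next, let $d(x)$ be the distance from $x$ to the nearest nucleus, and let $2d_l$ be the distance from the $l$-th nucleus to the nearest other one. Baxter's inequality, in the form due to Lieb and Yau (see \cite[Chapter 5]{LS}), reads
\begin{gather}
\frac V\alpha\ge-(2Z+1)\,\mathcal I+\frac{Z^2}8\sum_l\frac1{d_l},\qquad \mathcal I=\sum_{\rm electrons}\frac1{d(x_i)}.\label{eq.baxter}
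\end{gather}
Frank, Lieb and Seiringer \cite{FLS} proved that $\sum_{\rm electrons}|p_A|+V\ge0$ if $Z\alpha\le2/\pi$ and $\alpha$ is below a universal constant. By \eqref{eq.pull} the same holds for $\Pi_U+V$. Finally, diamagnetism gives $\Tr e^{-up_{A,U}^2}\le C|U|u^{-3/2}$. Thus $|p_{A,U}|$ has at most $C|U|E^3$ eigenvalues below $E$, and for $N^{\rm e}$ electrons
\begin{gather}
(N^{\rm e})^{4/3}\le C|U|^{1/3}\,\Pi_U.\label{eq.fermi}
\end{gather}

\begin{theorem}[Local Stability with a Remainder]\label{thm.stab}
There are $\tau,C>0$, independent of $U$ and $A$, such that $V\ge-C(\Pi_U+\cN)$ and
\begin{gather}
\Tr_{\cF(U)}\exp\Big[-\frac1T\big(X+C\cN+C|U^+|+\cB_U\big)\Big]\le1\label{eq.stab}
\end{gather}
for $X=h_U-\tau(\cK_U+\Pi_U+\cW)$, for $X=h_U$, and for $X=\cK_U$. Under the assumptions of Theorem \ref{thm.classical}, $\cB_U$ may be replaced by $10^{-3}\int_U|B|^2$.
\end{theorem}
\begin{proof}
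\emph{Step 1: the Coulomb energy.} Fix the nuclei. Apply Hardy's inequality, with a cutoff function, in the disjoint balls of radius $d_l$ around them. With diamagnetism this gives $d^{-2}\le8p_{A,U}^2+W$, where $W=C\max(d,d_l)^{-2}$ on the $l$-th Voronoi cell. Since $\int W^2\le C\sum d_l^{-1}$, we obtain from \eqref{eq.bks}, for a large universal $\lambda$,
\begin{gather*}
\Tr\big(\lambda|p_{A,U}|-d^{-1}\big)_-\le C(\lambda^2-8)^{-3/2}\sum_ld_l^{-1}\le\frac1{32}\sum_ld_l^{-1}.
\end{gather*}
By the Pauli principle $\mathcal I\le\lambda\Pi_U+\frac1{32}\sum d_l^{-1}$. Since $2Z+2\le4Z$, inequality \eqref{eq.baxter} yields
\begin{gather}
V\ge\alpha\mathcal I-4\lambda Z\alpha\,\Pi_U.\label{eq.V1}
\end{gather}

Now keep each particle independently with probability $e^{-2u|x_i-y|^2}$, and apply \eqref{eq.baxter} to the particles that are kept. Removing nuclei only increases $d$. Taking the expectation and integrating over $y\in\R^3$, we find
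\begin{gather*}
\sum_{i<l}z_iz_l\frac{e^{-u|x_i-x_l|^2}}{|x_i-x_l|}\ge-2^{3/2}(2Z+1)\,\mathcal I .
\end{gather*}
The function $e^{-|x|}$ is an average of the Gaussians $e^{-u|x|^2}$, so the same bound holds for the Yukawa potential. The Fourier transform of $(1-e^{-|x|})/|x|$ is $4\pi|k|^{-2}(1+|k|^2)^{-1}$. Therefore $V\ge\alpha\cW/4\pi^2-C\mathcal I-C\cN$. A convex combination with \eqref{eq.V1} gives
\begin{gather}
V\ge\tau_0\cW-\kappa\,\Pi_U-C\cN\label{eq.V2}
\end{gather}
with $\tau_0>0$ and $\kappa=4\lambda Z\alpha$. If $s=1/2$ and $\alpha_0(\nu)$ is small, \cite{FLS} also gives $V\ge-(\pi\nu/2)\Pi_U$. After another convex combination, \eqref{eq.V2} holds in that case with $\kappa=(1+\pi\nu/2)/2<1$.

\emph{Step 2: removal of the spin.} Let $\kappa<\kappa'<\mu$. The BKS inequality gives
\begin{gather}
\Tr\big(\mu|\cP_{A,U}|-\kappa'|p_{A,U}|\big)_-\le\Tr\big(\mu^2\cP_{A,U}^2-\kappa'^2p_{A,U}^2\big)_-^{1/2}.\label{eq.spin}
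\end{gather}
We claim that $\kappa'$ and $\mu$ can be chosen so that the right side is at most $\cB_U+C|U^+|$. By $\cP_A^2\ge p_A^2-q|B|$ and \eqref{eq.bks}, it is at most a universal constant times $\mu^4(\mu^2-\kappa'^2)^{-3/2}\alpha\int_U|B|^2$.

For $s=1/2$ we fix $\kappa'<\mu<1$ depending only on $\nu$. The last bound is then at most $10^{-3}\int_U|B|^2$ if $\alpha_0(\nu)$ is small. For $s>1/2$ and small $Z\alpha^2$ the same is true with $\kappa'=2\kappa$ and $\mu=3\kappa$. For $s>1/2$ in general we take $\kappa'=2\kappa$, use $p_A^2\le\cP_A^2+q|B|$ in \eqref{eq.spin}, and apply Theorem \ref{thm.plt} with $G^2=\mu^2/\kappa'^2-1$ and $\mu$ large. This proves the claim.

\emph{Step 3: the trace.} In all cases $(1-\tau)t(x)\ge\mu\sqrt x-C$ for small $\tau$. If also $\tau\le\min\{\tau_0,(\kappa'-\kappa)/2,1/2\}$, then Steps 1 and 2 show that each of the three operators $X$ satisfies
\begin{gather*}
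X+C\cN+C|U^+|+\cB_U\ge\sum_{\rm electrons}\tau|p_{A,U}|+\sum_{\rm nuclei}\Big(\frac{(-i\nabla-ZqA)_U^2}{4m'}+1\Big).
\end{gather*}
The right side describes two ideal gases. By the diamagnetic bound above, the logarithm of their grand canonical partition function is at most $C|U|$. Increasing $C$ gives \eqref{eq.stab}.
\end{proof}

\begin{corollary}[Cost of Removing Matter]\label{cor.remove}
Let $\Gamma$ be a state on $\cF(U)\otimes\mathcal H'$, and let $\Gamma'$ be its marginal on $\mathcal H'$, both of finite entropy. Let $A$ be a function of commuting observables on $\mathcal H'$. Then, for $X$ as in Theorem \ref{thm.stab},
\begin{gather}
\av X-TS(\Gamma)\ge-TS(\Gamma')-\av{C\cN+C|U^+|+\cB_U}.
\end{gather}
\end{corollary}
\begin{proof}
Let $Y\ge0$ be the operator in round brackets in \eqref{eq.stab}, and let $\Gamma''\ge(1-\varepsilon)\Gamma'$ be a faithful state on $\mathcal H'$. By the Gibbs variational principle and the Golden-Thompson inequality,
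\begin{gather*}
S(\Gamma)+\av{\log\Gamma''-Y/T}\le\log\Tr e^{\log\Gamma''-Y/T}\le\log\Tr\big(\Gamma''e^{-Y/T}\big)\le0 .
\end{gather*}
Since $\av{\log\Gamma''}\ge-S(\Gamma')+\log(1-\varepsilon)$, the claim follows as $\varepsilon\to0$.
\end{proof}

All states used below have a bounded number of particles, involve finitely many modes of the field, and have finite kinetic and field energy. They and their marginals have finite entropy.

\section{Soft and Hard Photons}\label{sec.field}
Modes that do not couple to matter cancel in \eqref{eq.F}. We may therefore add or remove such modes, or change their frequencies. We use this freedom twice.

Fix a small $\delta>0$. Choose smooth radial functions $u,v\ge0$ with $u^2+v^2=1$, such that $u=1$ for $|k|\le\delta$ and $u=0$ for $|k|\ge2\delta$. Add an uncoupled copy of every mode, and rotate each pair by the matrix $\left(\begin{smallmatrix}u&v\\-v&u\end{smallmatrix}\right)$. Then $\mathbf A$ becomes a sum of two fields built from different modes, with cutoffs $u\chi$ and $v\chi$. The first, the \emph{soft} field, is $\phi*\mathbf a$. Here $\phi$ is the Schwartz function with $\hat\phi(k)=\int\phi(x) e^{-ik\cdot x}dx=u\chi$, and $\mathbf a$ is the field with the sharp cutoff $1_{|k|\le2\delta}$.

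For the second, the \emph{hard} field $A^{\rm h}$, we keep all modes with $k\in[-\pi,\pi)^3$ and all three polarizations. We replace $|k|$ by a smooth radial function $\omega(k)\ge\delta/2$ that equals $|k|$ for $\delta\le|k|\le1$ and is constant for $|k|\ge2$. Let $\hat c(k)$ be the vector of the three annihilation operators with momentum $k$, and put
\begin{gather*}
c(x)=R^{-3/2}\sum_ke^{ik\cdot x}\hat c(k),\qquad\fn(x)=c^*(x)\cdot c(x),\qquad\xi_n=c(n)+c^*(n).
\end{gather*}
The $c(n)$, $n\in\Z^3/R\Z^3$, are independent vector oscillators. By Poisson summation,
\begin{gather}
A^{\rm h}(x)=\sum_{n\in\Z^3}g(x-n)\,\xi_n,\qquad \hat g(k)=\frac{v(k)\chi(k)}{\sqrt{2|k|}}\Big(1-\frac{k\otimes k}{|k|^2}\Big).
\end{gather}
The matrix $g$ is a real Schwartz function. On the lattice, $\omega$ acts as convolution with its rapidly decaying Fourier coefficients $\check\omega(n)$, $n\in\Z^3$. Neither $g$ nor $\check\omega$ depends on $R$. The model is still covariant under \emph{all} translations, which act by $c(x)\mapsto c(x+y)$.

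We write $H[X]$ for the second quantization of a one-photon operator $X$, and $\Xi(X)=\Tr e^{-H[X]/T}$. For a state $\Gamma$ of the oscillators, with or without matter, let
\begin{gather}
\cG(\Gamma)=\av{H[\omega]}-TS(\Gamma)+T\log\Xi(\omega).\label{eq.G}
\end{gather}
Without matter $\cG\ge0$, with equality for the Gibbs state. The free energy of matter and hard photons in a classical potential $\mathcal A$ is
\begin{gather}
F^{\rm h}(\mathcal A)=\min_\Gamma\big\{\av{h_\Omega(\mathcal A+A^{\rm h})}+\cG(\Gamma)\big\},\label{eq.Fh}
\end{gather}
where $\Gamma$ has $N$ nuclei and $ZN$ electrons. It depends on $\mathcal A$ only through $\curl\mathcal A$.

\begin{theorem}[Soft Photons are Classical]\label{thm.soft}
Let $\delta$ be small and $F=F(\Omega,N,R)$.
\begin{enumerate}
\item[(a)] For every measurable $w:\TT\to(0,1]$ there is a smooth periodic vector field $a$ with
\begin{gather*}
F\ge F^{\rm h}(\phi*a)+\frac{1-\delta}2\int_\TT w|\curl a|^2-C\delta^2\int_\TT w .
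\end{gather*}
\item[(b)] For every $a\in L^2(\TT)$ with $\curl a\in L^2(\TT)$,
\begin{gather*}
F\le F^{\rm h}(\phi*a)+\frac12\int_\TT|\curl a|^2+C\delta N .
\end{gather*}
\end{enumerate}
\end{theorem}
\begin{proof}
In the Gibbs state of the free soft modes, $\mathbf a$ is distributed as a centered Gaussian field $a$. Its covariance is $(2|k|)^{-1}\coth(|k|/2T)$ on the transverse modes with $0<|k|\le2\delta$.

(a) Apply the Golden-Thompson inequality to the energy of the soft modes and the rest of the Hamiltonian. This gives
\begin{gather}
e^{-F/T}\le\E\,e^{-F^{\rm h}(\phi*a)/T}.\label{eq.GT}
\end{gather}
The covariance of $\curl a$ is at most $T(1+\delta^2/3T^2)$. Hence the covariance $\mathcal C$ of $((1-\delta)w/T)^{1/2}\curl a$ satisfies $\mathcal C\le1-\delta/2$ and $\Tr\mathcal C\le C\delta^3\int w$. Consequently
\begin{gather}
\E\exp\Big(\frac{1-\delta}{2T}\int w|\curl a|^2\Big)=\det(1-\mathcal C)^{-1/2}\le\exp\Big(C\delta^2\int w\Big).\label{eq.gauss}
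\end{gather}
For some realization $a$, the ratio of the integrands in \eqref{eq.GT} and \eqref{eq.gauss} is at least the ratio of their expectations. This proves (a).

(b) By gauge invariance and the support of $\hat\phi$, we may assume that $a$ contains only transverse modes with $0<|k|\le2\delta$. Translate the Gibbs state of the soft modes by $a$. This preserves its entropy and raises its energy by $\frac12\int|\curl a|^2$. Use its product with the minimizer of $F^{\rm h}(\phi*a)$ as a trial state. The fluctuation of the soft field is independent of all other variables, and its variance is at most $CR^{-3}\sum_{0<|k|\le2\delta}|k|^{-2}\le C\delta$. Now apply Lemma \ref{lem.kin}(d).
\end{proof}

To cut the lattice we fix a large integer $M$, put $\eta=1/M$, and let $L$ be a power of $2$. A \emph{cube} will from now on be an element $Q$ of the grid $(-\frac12,L-\frac12)^3+L\Z^3$. Reflections in the faces of the cubes preserve $\Z^3$. We put
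\begin{gather*}
Q'=\{x\in Q:\dist(x,\partial Q)>\eta L\},\qquad A_Q(x)=\sum_{n\in Q}g(x-n)\xi_n .
\end{gather*}
Let $\omega_Q=(\check\omega(n-n'))_{n,n'\in Q}\ge\delta/2$, and define $\cG_Q$ by \eqref{eq.G} with $\omega_Q$ in place of $\omega$. These objects do not depend on $R$.

\begin{lemma}[Estimates on the Hard Photons]\label{lem.hard}
\leavevmode
\begin{enumerate}
\item[(a)] For a state $\Gamma$ of the oscillators alone and a measurable set $E\subset\TT$,
\begin{gather*}
\av{\|\curl A^{\rm h}\|^2_{H^3(E)}}\le80\,\cG(\Gamma)+C|E|,\qquad\int_E\av{\fn(x)}\,dx\le C_\delta\big(\cG(\Gamma)+|E|\big).
\end{gather*}
For a state $\Gamma$ of the oscillators in $Q$, $\av{\|\curl A_Q\|^2_{H^3(\R^3)}}\le80\,\cG_Q(\Gamma)+CL^3$.
\item[(b)] Consider a family of cubes that embed disjointly in $\TT$. Let $\omega_O$ be the compression of $\omega$ to the set $O$ of the remaining sites, and let $\omega'=\omega_O\oplus\bigoplus_Q\omega_Q$. Then
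\begin{gather*}
\pm\big(H[\omega]+T\log\Xi(\omega)-H[\omega']-T\log\Xi(\omega')\big)\le\sum_Q\mathcal E_Q,\\
\mathcal E_Q=C_\delta\sum_{n\in Q,\ n'\in\Z^3\setminus Q}|\check\omega(n-n')|\big(\fn(n)+\fn(n')+1\big).
\end{gather*}
\item[(c)] For a vector field $b$ on $\R^3$ let
\begin{gather*}
\Theta_Q=\int_{\R^3}\frac{|b(x)|^2\,dx}{(1+\dist(x,Q))^8}+\sum_{n\in\Z^3}\frac{|\xi_n|^2}{(1+\dist(n,Q))^8}.
\end{gather*}
If $L$ is large, depending on $\delta$ and $\eta$, then $\phi*(1_{Q^c}b)$, $A^{\rm h}-A_Q$, and their derivatives up to order four are bounded on $(Q')^+$ by $(L^{-100}\Theta_Q)^{1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $0\le X\le\omega/2$. Since $(e^x-1)^{-1}\le1/x$, the derivative of $\log\Xi(\omega-\lambda X)$ with respect to $\lambda\in[0,1]$ is at most $\Tr X(\omega-\lambda X)^{-1}\le2\Tr X\omega^{-1}$. The Gibbs principle for $H[\omega-X]$ therefore gives
\begin{gather}
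\av{H[X]}\le\cG(\Gamma)+2T\Tr X\omega^{-1}.\label{eq.ent}
\end{gather}
Each component of $\partial^\gamma\curl A^{\rm h}(x)$ has the form $Y+Y^*$ with an annihilation operator $Y$, and $(Y+Y^*)^2\le4Y^*Y+2[Y,Y^*]$. Sum $Y^*Y$ over the components and over $\gamma$, and integrate over $E$. The result is $20H[X]$, where $0\le X\le\omega/2$ by Plancherel's theorem, and $\Tr X\omega^{-1}\le C|E|$. The commutators contribute at most $C|E|$. This proves the first bound.

The bound for $A_Q$ follows in the same way with $\omega_Q$ in place of $\omega$. Finally, $\int_E\fn=H[X]$ with $0\le X\le1$ and $\Tr X=3|E|$, and we apply \eqref{eq.ent} to $\delta X/4$.

(b) The operator $\omega-\omega'$ is a sum of the hopping terms $\check\omega(n-n')$ that leave or enter one of the cubes. Use the Schwarz inequality on each of them. For the partition functions, use that $\log\Xi$ is Lipschitz in trace norm on the operators bounded below by $\delta/2$.

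(c) This follows from the Schwarz inequality, since $\phi$ and $g$ are Schwartz functions and $\dist((Q')^+,Q^c)\ge\eta L-4$.
\end{proof}

If the occupation numbers $\fn(n)$ have means bounded by $C_\delta$, then $\mathcal E_Q$ has mean at most $C_\delta L^2$, and the sum in $\Theta_Q$ has mean at most $C_\delta L^3$.

\section{The Main Localization}\label{sec.cut}
A \emph{cell} on a cube $Q$ is a triple $(b,\mathcal A,\Gamma)$ of the following kind. The field $b$ is smooth and divergence-free on $\overline Q$, and $\mathcal A$ is a smooth vector potential on $\overline{Q'}$. The state $\Gamma$ describes the oscillators in $Q$ together with definite numbers $N^{\rm e}$ of electrons and $N^{\rm n}$ of nuclei in $Q'$, where $N^{\rm e}+N^{\rm n}\le L^{15}$. The free energy and the mismatch of the cell are
\begin{gather}
\Phi=\av{h_{Q'}(\mathcal A+A_Q)}+\cG_Q(\Gamma)+\frac12\int_Q|b|^2,\qquad\epsilon=\sup_{Q'}|\curl\mathcal A-\phi*(1_Qb)|^2 .
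\end{gather}
The \emph{empty cell} has $b=\mathcal A=0$, no matter, and the oscillators in their Gibbs state. It has $\Phi=0$.

Let $\varrho$ be the charge density of $\Gamma$. Let $\tilde\varrho$ be its convolution with $(\eta L)^{-3}\zeta(\cdot/\eta L)$, where $\zeta$ is a fixed smooth radial probability density supported in $|x|<1/2$. We write $D(\varrho)=\frac12\iint\varrho(x)\varrho(y)|x-y|^{-1}dx\,dy$.

From now on $o(1)$ denotes a quantity that tends to zero as $L\to\infty$ with $\delta$ and $\eta$ fixed. We call a pair $(\rho,f)$ \emph{attainable} if for all small $\delta$ and $\eta$, and all sufficiently large $L$, there is a random cell such that
\begin{gather}
\E\,\Phi\le\big(f+C\delta+C\eta+o(1)\big)L^3,\label{eq.c1}\\
\E N^{\rm e}=Z\,\E N^{\rm n},\qquad \rho-C\eta-o(1)\le L^{-3}\,\E N^{\rm n}\le\rho+o(1),\label{eq.c2}\\
\E\Big[\av{\cK_{Q'}(\mathcal A+A_Q)}+\int_Q|b|^2\Big]\le C_\delta L^3,\qquad\max_{n\in Q}\E\av{\fn(n)}\le C_\delta,\qquad\E\,\epsilon\le L^{-50},\label{eq.c3}\\
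\E\,D(\tilde\varrho)=o(1)L^3,\qquad\|\E\varrho\|_1\le1.\label{eq.c4}
\end{gather}
Mixing two random cells shows that the attainable pairs form a convex set.

\begin{theorem}[Extraction of a Random Cell]\label{thm.cut}
Along an admissible sequence of density $\rho$, the ratio $F(\Omega_j,N_j,R_j)/|\Omega_j|$ is bounded. If $f$ is one of its limit points, then $(\rho,f)$ is attainable.
\end{theorem}
\begin{proof}
We omit the index $j$, which is always taken large after the other parameters have been fixed.

\emph{Step 1: a priori bounds.} By an \emph{atom} we mean a product of one nuclear orbital and a Slater determinant of $Z$ electronic orbitals, all smooth, radial and supported in one ball. Put $N$ atoms into disjoint balls of a fixed small radius in $\Omega$, and put the photons in their Gibbs state. By Newton's theorem the atoms do not interact, so Lemma \ref{lem.kin}(d) gives $F\le C|\Omega|$.

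Choose $r_j\to\infty$ so slowly that $\Sigma=\{x\in\TT:\dist(x,\Omega)<r_j\}$ has volume at most $2|\Omega|$. Put $w=(1+\dist(\cdot,\Sigma))^{-4}$. By Vitali's covering lemma the $r$-neighborhood of $\Sigma$ has volume at most $C(1+r)^3|\Sigma|$, so $\int w\le C|\Omega|$. Let $a$ be given by Theorem \ref{thm.soft}(a), and put $b=\curl a$ and $\mathcal A=\phi*a$. Let $\Gamma$ be the minimizer in \eqref{eq.Fh}, and $\Gamma^{\rm ph}$ its marginal on the oscillators. Unless otherwise indicated, all operators are evaluated at the potential $\mathcal A+A^{\rm h}$.

Plancherel's theorem gives $\|\phi*(1_\Sigma b)\|^2_{H^3(\TT)}\le20\int w|b|^2$. On $\Omega^+$, the function $\partial^\gamma\phi*(1_{\Sigma^c}b)$ is bounded by the convolution of $w^{1/2}|b|$ with $(1+|x|)^2|\partial^\gamma\phi|1_{|x|\ge r_j-4}$. The $L^1$ norm of this kernel tends to zero. Together with Lemma \ref{lem.hard}(a) we obtain
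\begin{gather*}
\av{\cB_\Omega}\le\frac18\int w|b|^2+\frac12\cG(\Gamma^{\rm ph})+C|\Omega| .
\end{gather*}
Theorem \ref{thm.soft}(a) and Corollary \ref{cor.remove} now give
\begin{gather*}
F\ge\tau\av{\cK_\Omega+\Pi_\Omega+\cW}+\frac12\cG(\Gamma^{\rm ph})+\frac14\int w|b|^2-C|\Omega| .
\end{gather*}
Hence $F/|\Omega|$ is bounded and, with $C$ independent of $\delta$,
\begin{gather}
\av{\cK_\Omega+\Pi_\Omega+\cW+\cB_\Omega}+\cG(\Gamma^{\rm ph})+\int w|b|^2\le C|\Omega|,\qquad\av V\ge-C|\Omega|.\label{eq.apriori}
\end{gather}
In particular,
\begin{gather}
F\ge\av{\cK_\Omega+V}+\cG(\Gamma)+\frac12\int_\Sigma|b|^2-C\delta|\Omega|.\label{eq.start}
\end{gather}

\emph{Step 2: the electrostatic energy at the scale $L$.} Let
\begin{gather*}
\cW_L=\int_{\R^3}\frac{L^2\,|\sum_iz_ie^{ik\cdot x_i}|^2}{(1+L^2|k|^2)^2}\,dk .
\end{gather*}
The sum of $\cW_L$ over $L=1,2,4,\dots$ is at most $C\cW$. Pass to a subsequence along which $F/|\Omega|\to f$ and $\av{\cW_L}/|\Omega|$ converges for each such $L$. By \eqref{eq.apriori} and Fatou's lemma, the limits are summable in $L$. Thus, for $j$ large depending on $L$,
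\begin{gather}
\av{\cW_L}=o(1)|\Omega|.\label{eq.scale}
\end{gather}

\emph{Step 3: cutting.} Choose a smooth function $0\le\theta\le1$ on the unit cube, with $\sqrt{1-\theta^2}$ smooth, that is supported at distance more than $\eta$ from the boundary and equals $1$ at distance more than $2\eta$. Let $\theta_Q$ be its rescaling to $Q$.

Translate the whole system $(\Omega,b,\mathcal A,\Gamma)$ by $-y$, where $y\in\R^3$, and consider the cubes that meet $\Omega-y$. They lie in $\Sigma-y$. Let the \emph{corridor} $U_0$ consist of the points of $\Omega-y$ at distance less than $3\eta L$ from the faces of the grid. Apply Lemma \ref{lem.kin}(b) with the functions $\theta_Q$ and $(1-\sum\theta_Q^2)^{1/2}$, and with the sets $Q'$ and $U_0$. The localized state has the same entropy as $\Gamma$ and the same marginal on the oscillators. It satisfies
\begin{gather}
\Big\langle\cK_{U_0}+\sum_Q\cK_{Q'}\Big\rangle\le\av{\cK_\Omega}+o(1)|\Omega|,\qquad\Big\langle\sum_Q\Pi_{Q'}\Big\rangle\le C|\Omega|.\label{eq.lockin}
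\end{gather}
Given their positions, the particles are assigned to the regions independently, and a particle at $x$ is assigned to $Q'$ with probability $\theta_Q(x)^2$.

Now measure the list $\mathbf N=(N_Q^{\rm e},N_Q^{\rm n})_Q$ of particle numbers. Let $p_{\mathbf N}$ be the probability of an outcome and $\Gamma_{\mathbf N}$ the resulting state. The measurement does not change the mean of any observable that we use, and
\begin{gather}
S(\Gamma)\le\sum_{\mathbf N}p_{\mathbf N}S(\Gamma_{\mathbf N})-\sum_{\mathbf N}p_{\mathbf N}\log p_{\mathbf N}\le\sum_{\mathbf N}p_{\mathbf N}S(\Gamma_{\mathbf N})+C\frac{\log L}{L^3}|\Omega|.\label{eq.pinch}
\end{gather}
For the last bound we used that a random natural number with mean $x$ has entropy at most $1+\log(1+x)$, which is concave in $x$.

Fix a reference cube, and let $\cY$ be the set of $y$ for which it meets $\Omega-y$. Then $|\cY|/|\Omega|\to1$. Choose $y$ uniformly in $\cY$, then choose $\mathbf N$ with probability $p_{\mathbf N}$, and denote the expectation by $\E$. For a quantity $X_Q$ attached to each cube in a translation covariant way,
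\begin{gather}
\frac1{L^3}\int_{[0,L)^3}dy\sum_{\mathbf N}p_{\mathbf N}\sum_QX_Q=\frac{|\cY|}{L^3}\,\E X_Q.\label{eq.average}
\end{gather}
Under the sign $\E$, the letter $Q$ always denotes the reference cube.

For every $n\in\Z^3$, Lemma \ref{lem.hard}(a) and \eqref{eq.apriori} give
\begin{gather*}
\E\av{\fn(n)}=|\cY|^{-1}\int_{\cY+n}\Tr\big(\Gamma\,\fn(x)\big)\,dx\le C_\delta .
\end{gather*}
Also $w(x+y)\ge(1+\dist(x,Q))^{-4}$ for $y\in\cY$, so the translated field satisfies $\E|b(x)|^2\le C(1+\dist(x,Q))^4$. With \eqref{eq.lockin} we conclude that
\begin{gather}
\E\av{\cK_{Q'}+\Pi_{Q'}}\le CL^3,\qquad\E\av{\Theta_Q}\le C_\delta L^3,\qquad\E\av{\mathcal E_Q}\le C_\delta L^2.\label{eq.local}
\end{gather}
The mean densities of nuclei and electrons in the reference cube are exactly $\theta_Q^2N/|\cY|$ and $\theta_Q^2ZN/|\cY|$. In particular, the mean charge density vanishes identically.

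\emph{Step 4: the Coulomb energy of a cube.} Let $V_Q$ be the Coulomb energy of the particles assigned to $Q'$. The average \eqref{eq.average} of $\sum_Q\av{V_Q}$ is the expectation in $\Gamma$ of the interaction obtained from $V$ by replacing $1/|x|$ with $\Upsilon(x/L)/|x|$, where
\begin{gather*}
\Upsilon(x)=\int\theta(x')^2\,\theta(x+x')^2\,dx' .
\end{gather*}
The function $\Upsilon\in C_0^\infty$ is even, and $1-C\eta\le\Upsilon(0)\le1$. The kernel $(\Upsilon(0)-\Upsilon(x))/|x|$ is continuous and vanishes at the origin. Its Fourier transform is
\begin{gather*}
\frac1{2\pi^2}\int\hat\Upsilon(k')\big(|k|^{-2}-|k-k'|^{-2}\big)\,dk' .
\end{gather*}
This is bounded below, and it is $O(|k|^{-4})$ at infinity because $\hat\Upsilon$ is an even Schwartz function. It is therefore at least $-C_\eta(1+|k|^2)^{-2}$. Using \eqref{eq.apriori} and \eqref{eq.scale}, we get
\begin{gather}
\frac{|\cY|}{L^3}\,\E\av{V_Q}\le\Upsilon(0)\av V+C_\eta\av{\cW_L}\le\av V+\big(C\eta+o(1)\big)|\Omega|.\label{eq.coul}
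\end{gather}

The same computation applies to the energy $D$ of the smeared charges of the particles assigned to $Q'$. The kernel is now $L^{-1}\Psi(x/L)$ with $\Psi\in C_0^\infty$ depending only on $\eta$, and the diagonal terms are at most $C_\eta/L$ per particle. The average is thus at most $C_\eta(\av{\cW_L}+N/L)$. Since $D$ is convex, the charge density $\varrho_Q$ of these particles in the state $\Gamma_{\mathbf N}$ satisfies
\begin{gather}
\E\,D(\tilde\varrho_Q)=o(1)L^3.\label{eq.smear}
\end{gather}

The capacity of $Q$ is of order $L$, so $(ZN_Q^{\rm n}-N_Q^{\rm e})^2\le CL\,D(\tilde\varrho_Q)$. By \eqref{eq.fermi}, \eqref{eq.local} and \eqref{eq.smear}, the number $\cN_Q=N^{\rm e}_Q+N_Q^{\rm n}$ therefore satisfies $\E\,\cN_Q^{4/3}\le CL^4$. Call a cube \emph{crowded} if $\cN_Q>L^{15}$. Then
\begin{gather}
\E\big[(\cN_Q+L^3)1_{\rm crowded}\big]\le C/L.\label{eq.crowded}
\end{gather}

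\emph{Step 5: the free energy.} Fix $y$ and $\mathbf N$. Use Corollary \ref{cor.remove} to remove from $\Gamma_{\mathbf N}$ first the matter in the corridor, with $X=\cK_{U_0}$, and then the matter in each crowded cube, with $X=h_{Q'}$. Let $\Gamma_Q$ be the marginal of the remaining state on the oscillators in $Q$ and, if $Q$ is not crowded, on the matter in $Q'$. Apply the subadditivity of entropy and Lemma \ref{lem.hard}(b), and drop the non-negative contribution of the sites in $O$. With expectations taken in $\Gamma_{\mathbf N}$, the result is
\begin{align}
\Big\langle\cK_{U_0}+\sum_Qh_{Q'}\Big\rangle+\cG(\Gamma_{\mathbf N})\ge{}&\sum_{\rm not\ crowded}\big(\av{h_{Q'}}+\cG_Q(\Gamma_Q)\big)\nonumber\\
&+\sum_{\rm crowded}\big(\cG_Q(\Gamma_Q)-\av{\cB_{Q'}}-C\cN_Q-CL^3\big)\nonumber\\
&-\av{C\cN_{U_0}+C|U_0^+|+\cB_{U_0}}-\sum_Q\av{\mathcal E_Q}.\label{eq.split}
\end{align}
A given point of $\Omega^+$ is moved into $U_0^+$ for a fraction at most $C\eta$ of the $y\in[0,L)^3$. By \eqref{eq.apriori} and \eqref{eq.local}, the average of the last line of \eqref{eq.split} is at least $-(C\eta+o(1))|\Omega|$.

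To a cube that is not crowded we attach the cell $(b,\mathcal A,\Gamma_Q)$. By Lemmas \ref{lem.kin}(c) and \ref{lem.hard}(c), its free energy satisfies
\begin{gather}
\Phi\le\av{h_{Q'}}+\cG_Q(\Gamma_Q)+\frac12\int_Q|b|^2+L^{-1}\av{\cK_{Q'}}+CL^{-84}\av{\Theta_Q}.\label{eq.good}
\end{gather}
To a crowded cube we attach the empty cell. On such a cube we split the magnetic field into $\phi*(1_Qb)$, $\curl A_Q$, and the tails. Plancherel's theorem and Lemma \ref{lem.hard}(a),(c) then give
\begin{gather}
\av{\cB_{Q'}}\le\frac12\int_Q|b|^2+\cG_Q(\Gamma_Q)+CL^3+CL^{-97}\av{\Theta_Q}.\label{eq.bad}
\end{gather}
So a crowded cube pays for the term $\cB_{Q'}$ with its own field energy.

Insert \eqref{eq.lockin}, \eqref{eq.pinch} and \eqref{eq.coul} into \eqref{eq.start}. Then apply \eqref{eq.split}--\eqref{eq.bad} and average, using \eqref{eq.local} and \eqref{eq.crowded} for the errors. We obtain
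\begin{gather*}
F\ge\frac{|\cY|}{L^3}\,\E\,\Phi-\big(C\delta+C\eta+o(1)\big)|\Omega| ,
\end{gather*}
which is \eqref{eq.c1}. The bounds \eqref{eq.c3} follow from Step 3 and Lemmas \ref{lem.kin}(c) and \ref{lem.hard}(c). The first bound in \eqref{eq.c4} follows from \eqref{eq.smear}.

By \eqref{eq.crowded}, emptying the crowded cubes changes the mean densities by at most $C/L$ in $L^1$. To restore exact neutrality of the mean, we replace the cell, with a suitable probability $O(1/L)$, by the empty cell with one electron or one nucleus added in a fixed orbital. This preserves the previous bounds, and gives \eqref{eq.c2} and the second bound in \eqref{eq.c4}.
\end{proof}

\section{The Thermodynamic Limit}\label{sec.paste}
A cell can be moved to another cube by translations and by reflections in the faces of the grid. Under a reflection $\mathcal O$ of the $i$-th coordinate, $\mathcal A$ and the oscillators transform as vectors, $b$ transforms as a pseudovector, and spinors are multiplied by $\sigma_i$. The operator $\cP_A$ then only changes sign. Moreover $g(\mathcal Ox)=\mathcal Og(x)\mathcal O$, and $\phi$ and $\check\omega$ are invariant. Hence such a \emph{mirror image} has the same values of $\Phi$, $\epsilon$, $\av{\cK_{Q'}}$ and $D(\tilde\varrho)$ as the original cell.

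We group the cubes into \emph{blocks} of side $(M+2)L$. The $M^3$ interior cubes of a block form its \emph{core}.

\begin{lemma}[Closing the Flux]\label{lem.flux}
Let $b$ be smooth and divergence-free on the closure of a cube $Q$. For any block there is a vector field $a\in L^2(\R^3)$, supported in the block and with $\curl a\in L^2(\R^3)$, that has the following properties. In each cube of the core, $a$ is smooth and $\curl a$ is a mirror image of $b$. The integral of $|\curl a|^2$ over any other cube is at most $C\int_Q|b|^2$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem.gauge}, $b=\curl a_0$ with $a_0$ smooth on $\overline Q$ and $\|a_0\|_{L^2(Q)}\le CL\|b\|_{L^2(Q)}$. Extend $a_0$ to $\R^3$ by repeated reflection in the faces of the grid. Its tangential components are continuous across every face. The distributional curl therefore has no singular part, and it consists of the mirror images of $b$. Now multiply by a function that equals $1$ on the core, is supported in the block, and has gradient at most $C/L$.
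\end{proof}

\begin{theorem}[Assembly of Cells]\label{thm.paste}
If $(\rho,f)$ is attainable, then $\limsup_jF(\Omega_j,N_j,R_j)/|\Omega_j|\le f$ for every admissible sequence of density $\rho$.
\end{theorem}
\begin{proof}
Fix $\delta$, $\eta$, a large $L$, and a random cell satisfying \eqref{eq.c1}--\eqref{eq.c4}. We omit the index $j$ and take it large. By van Hove's condition, the blocks contained in $\Omega$ fill all but a vanishing fraction of it. Select $J=\lfloor(1-\eta)|\Omega|(M+2)^{-3}L^{-3}\rfloor$ of them. The others form the \emph{reserve}, whose volume is at least $\eta|\Omega|/2$.

\emph{Step 1: the trial state.} Draw $J$ independent copies of the random cell, with fields $b_i$ and free energies $\Phi_i$. In the $i$-th selected block apply Lemma \ref{lem.flux} to $b_i$, and put the corresponding mirror images of the $i$-th cell on the cubes of the core. Let $a$ be the sum of the resulting potentials, extended $R\Z^3$-periodically. On each cube of the reserve put the empty cell, to which a pure state of at most $CL^3$ particles will be added in Step 3. Put all other oscillators in the Gibbs state of $\omega_O$.

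Let $\Theta_Q$ be defined with $b=\curl a$. On a cube $Q$ carrying a cell with potential $\mathcal A$ and mismatch $\epsilon_Q$, Lemma \ref{lem.hard}(c) gives
\begin{gather*}
\sup_{Q'}|\curl(\phi*a-\mathcal A)|^2\le2\big(\epsilon_Q+L^{-100}\av{\Theta_Q}\big).
\end{gather*}
By Lemma \ref{lem.gauge}, after a gauge transformation of the cell, $|\phi*a-\mathcal A|^2$ is bounded on $Q'$ by $CL^2$ times this quantity. We use the tensor product of the transformed states in \eqref{eq.Fh}, with the classical potential $\phi*a$.

By Newton's theorem, the Coulomb energy between different cubes is
\begin{gather*}
\alpha D\Big(\sum_Q\tilde\varrho_Q\Big)-\alpha\sum_QD(\tilde\varrho_Q)\le2\alpha D\Big(\sum_{\rm cores}\tilde\varrho_Q\Big)+2\alpha D\Big(\sum_{\rm reserve}\tilde\varrho_Q\Big).
\end{gather*}
Provided that the total particle numbers are $N$ and $ZN$, Theorem \ref{thm.soft}(b) and Lemmas \ref{lem.kin}(a),(c) and \ref{lem.hard}(b),(c) give
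\begin{gather}
F\le M^3\sum_{i=1}^J\Phi_i+X+X'+C\delta|\Omega|,\label{eq.upper}
\end{gather}
where
\begin{align*}
X={}&CM^2\sum_{i=1}^J\int|b_i|^2+2\alpha D\Big(\sum_{\rm cores}\tilde\varrho_Q\Big)+\frac1L\sum_{\rm cores}\av{\cK_{Q'}}\\
&+\sum_{\rm cores,\ reserve}\Big(\av{\mathcal E_Q}+CL^{18}\big(\epsilon_Q+L^{-100}\av{\Theta_Q}\big)\Big),\\
X'={}&2\alpha D\Big(\sum_{\rm reserve}\tilde\varrho_Q\Big)+\sum_{\rm reserve}\av{2\cK_{Q'}+V_Q}.
\end{align*}
Here $\cK_{Q'}$ is evaluated at the potential $\mathcal A+A_Q$ of the cell. Note that $X\ge0$, and that $X$ does not depend on the matter in the reserve.

\emph{Step 2: choice of the realization.} In the Gibbs states of $\omega_O$ and $\omega_Q$ the occupation numbers are bounded by $C_\delta$. By \eqref{eq.c3} and Lemma \ref{lem.flux}, we have $\E\av{\mathcal E_Q}\le C_\delta L^2$ and $\E\av{\Theta_Q}\le C_\delta L^3$. The first term of $X$ has mean at most $C_\delta\eta|\Omega|$. For the second, the independence of the blocks gives
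\begin{gather*}
\E\,D\Big(\sum_{\rm cores}\tilde\varrho_Q\Big)\le D\Big(\sum_{\rm cores}\E\tilde\varrho_Q\Big)+JM^6\,\E\,D(\tilde\varrho).
\end{gather*}
The last term is $o(1)|\Omega|$ by \eqref{eq.c4}. Each function $\E\tilde\varrho_Q$ is supported in $Q$ and has integral zero by \eqref{eq.c2}. Its squared $L^2$ norm is at most $C_\eta L^{-3}$ by \eqref{eq.c4}. Now $D$ is a multiple of the square of the norm dual to $\|\nabla\cdot\|_2$. Poincar\'e's inequality on each cube therefore gives
\begin{gather*}
D\Big(\sum_{\rm cores}\E\tilde\varrho_Q\Big)\le CL^2\sum_{\rm cores}\|\E\tilde\varrho_Q\|_2^2=o(1)|\Omega| .
\end{gather*}
Altogether $\E X\le(C_\delta\eta+o(1))|\Omega|$.

With probability at least $1/2$ we have $X\le2\E X$. By the law of large numbers, $J^{-1}\sum\Phi_i$ exceeds the right side of \eqref{eq.c1} by at most $1$, with probability tending to one as $J\to\infty$. By Chebyshev's inequality, the total numbers of electrons and of nuclei in the cores differ from their means by at most $J^{0.55}$, also with probability tending to one. We fix a realization with all these properties.

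\emph{Step 3: the missing particles.} By \eqref{eq.c2} and the choice of $J$, the numbers of electrons and nuclei still to be placed are non-negative and at most $C\eta|\Omega|$. Their total charge is $O(J^{0.55})$. Group them into atoms, as in the proof of Theorem \ref{thm.cut}, and $O(J^{0.55})$ single particles in radial orbitals. Put each of these into its own ball, inside the sets $Q'$ of the reserve. Since the reserve has volume at least $\eta|\Omega|/2$, the radius of the balls can be chosen independently of $\delta$, $\eta$, $L$ and $j$.

By Lemma \ref{lem.kin}(d), each particle has kinetic energy at most $C_\delta$. The atoms create no electric field outside their balls, and smearing decreases $D$. The electrostatic energy of $n$ single particles in disjoint balls is at most $Cn^{5/3}$. Hence
\begin{gather*}
X'\le C_\delta\eta|\Omega|+CJ^{11/12}.
\end{gather*}
Finally, $JM^3L^3=(1-O(\eta))|\Omega|$, so \eqref{eq.upper} yields
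\begin{gather*}
\limsup_{j\to\infty}\frac F{|\Omega|}\le f+C\delta+C_\delta\eta+o(1).
\end{gather*}
Let $L\to\infty$, then $\eta\to0$, and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $T>0$, and take two admissible sequences of density $\rho$. By Theorem \ref{thm.cut}, the lower limit $f$ of $F/|\Omega|$ along the first is finite, and $(\rho,f)$ is attainable. By Theorem \ref{thm.paste}, the upper limit along the second is at most $f$. Since both sequences are arbitrary, the limit exists and depends only on $\rho$. It is the smallest $f$ for which $(\rho,f)$ is attainable. The attainable pairs form a convex set, so the limit is a convex function of $\rho$.

For $T=0$, omit all entropies and the terms $T\log\Xi$, and replace Gibbs states by ground states. Corollary \ref{cor.remove} becomes the inequality $X+C\cN+C|U^+|+\cB_U\ge0$, which is contained in Theorem \ref{thm.stab}, and \eqref{eq.ent} becomes trivial. The only statement that needs a different proof is Theorem \ref{thm.soft}(a). It follows from Lemma \ref{lem.zero}, on choosing $a$ to be an approximate minimizer of $F^{\rm h}(\phi*a)+\frac12\int w|\curl a|^2$.
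\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.classical}]
Use Theorem \ref{thm.stab} with $\cB_U=10^{-3}\int_U|B|^2$. Repeat Sections \ref{sec.cut} and \ref{sec.paste} on $\R^3$, without oscillators, with $\delta=0$ and $w=1$, and with $\phi$ replaced by the Dirac measure. The definition \eqref{eq.Fcl} takes the place of Theorem \ref{thm.soft}. The errors involving $\mathcal E_Q$, $\Theta_Q$ and $\epsilon$ are absent, and \eqref{eq.bad} is immediate.

The potential $a$ built in the proof of Theorem \ref{thm.paste} has compact support but is not smooth. Its mollifications converge uniformly on the sets $Q'$ that contain matter, and their curls converge in $L^2$. By Lemma \ref{lem.kin}(c) it may therefore be used in \eqref{eq.Fcl}.
\end{proof}

\appendix
\section{Appendix}
\subsection{Vector Potentials on a Box}
\begin{lemma}[Poincar\'e Gauge]\label{lem.gauge}
Let $b$ be smooth and divergence-free on a closed rectangular box $K$ of diameter $r$. Then $b$ has a smooth vector potential $a$ on $K$ with $\|a\|_\infty\le r\|b\|_\infty$ and $\|a\|_2\le\sqrt8\,r\|b\|_2$.
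\end{lemma}
\begin{proof}
For each $y\in K$, the inner integral in
\begin{gather*}
a(x)=\frac1{|K|}\int_Kdy\int_0^1u\,b\big(ux+(1-u)y\big)\times(x-y)\,du
\end{gather*}
has curl equal to $b$. The first bound is clear. For the second, apply the Schwarz inequality and integrate over $x$. Then take $ux+(1-u)y$ as a new variable, in place of $x$ if $u\ge1/2$ and in place of $y$ otherwise.
\end{proof}

\subsection{Soft Photons at Zero Temperature}
The following is a version of the local bounds on the field energy used in \cite{BFG}.
\begin{lemma}[Local Field Energy]\label{lem.zero}
For $0\le w\le1$, the energy $H_f^{\rm soft}$ of the modes with $0<|k|\le2\delta$ satisfies
\begin{gather*}
H_f^{\rm soft}\ge\frac12\int_\TT w|\curl\mathbf a|^2-C\delta^4\int_\TT w .
\end{gather*}
\end{lemma}
\begin{proof}
On the finite-dimensional real space of soft transverse fields $a$ we have
\begin{gather*}
H_f^{\rm soft}=\tfrac12\big(-\Delta_a+\||k|a\|^2-\Tr|k|\big),\qquad\int w|\curl a|^2=(|k|a,W|k|a),
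\end{gather*}
where $0\le W\le1$ and $\Tr W\le C\delta^3\int w$. The bottom of the spectrum of $H_f^{\rm soft}-\frac12\int w|\curl\mathbf a|^2$ is
\begin{gather*}
\tfrac12\Tr\big|(1-W)^{1/2}|k|\big|-\tfrac12\Tr|k|\ \ge\ \tfrac12\Tr\big((1-W)^{1/2}-1\big)|k|\ \ge\ -\delta\Tr W .\qedhere
\end{gather*}
\end{proof}

\end{document}
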